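\documentclass[11pt,draftcls,onecolumn]{IEEEtran}
\usepackage{amsfonts,amsmath,amssymb,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Fc}{\overline{\mathcal{F}}}
\newcommand{\I}{\mathcal{I}}

\begin{document}

\title{Exact Threshold of the Belgian Chocolate Problem: Extremal Interpolation and Analytic Solution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Belgian chocolate problem asks for which $\delta$ the plant $(s^2-1)/(s^2-2\delta s+1)$ can be stabilized by a controller that is itself stable and minimum phase. Earlier work has placed the threshold $\delta^*$ between $0.9808348$ and $0.999579$. This paper determines the threshold. We treat the problem as a gain margin problem in which the interval of gains is replaced by three isolated gains, and we construct its extremal closed-loop function. This gives the following results: 1) $\delta^*=\tanh L^*$, where $L^*$ is the unique $L$ for which an explicit positive integral operator on $[-L,L]$ has spectral radius one; 2) no controller of any order exists for $\delta\geq\delta^*$, while a controller of order $O((\delta^*-\delta)^{-2})$ exists for $\delta<\delta^*$; 3) $0.98721<\delta^*<0.98727$. The last result follows from an eight-point quadrature with a proved error bound.
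\end{abstract}

\section{Introduction}

Simultaneous stabilization asks for one controller that stabilizes several given plants. For two scalar plants the question reduces to stabilization by a stable controller, which is decided by the parity interlacing property \cite{YBL74}. For three plants it is closely tied to stabilization by a controller that is both stable and minimum phase, and conditions on the real axis are no longer sufficient \cite{BGMR94}. To show how little was understood about this case, Blondel \cite{B94} proposed the plant
\begin{equation}
P(s)=\frac{s^2-1}{s^2-2\delta s+1},\qquad 0<\delta<1. \label{plant}
\end{equation}
He offered one kilogram of Belgian chocolate for deciding whether such a controller exists when $\delta=0.9$, and another for finding the range of $\delta$ in which it exists. This range is an interval with an upper end $\delta^*$. The determination of $\delta^*$ is known as the Belgian chocolate problem.

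Lower bounds on $\delta^*$ have come from searches over controllers of fixed order. Patel et al.\ \cite{PDV02} settled the case $\delta=0.9$ by a randomized search and reached $0.9372$. Burke et al.\ \cite{BHLO06} reached $0.94375$ by nonsmooth optimization, and Chang and Sahinidis \cite{CS07} reached $0.973974$ by global optimization. Boston \cite{Bo12}, and then Charles and Boston \cite{CB18}, prescribed multiple roots on the imaginary axis and solved the resulting algebraic equations. The bound $0.9808348$ in \cite{CB18} is the largest one known to us.

Upper bounds must hold for all orders at once, and they have come from function theory. Blondel et al.\ \cite{BRS95} obtained a bound of about $0.99998$ by studying the zeros and $1$-points of holomorphic functions. Bergweiler and Eremenko \cite{BE13} related the problem to Gol'dberg's constants. Using the modular function and the hyperbolic metric, they proved $\delta^*<0.999579$, which is the smallest upper bound known to us.

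These two bounds are far apart: their distances from $1$ differ by a factor of $45$. A search at fixed order cannot show that its result is optimal, and the function-theoretic estimates do not identify an extremal function.

There is a related problem in which both difficulties have been overcome. If the loop must be stable for an interval of gains, the complementary sensitivity function must omit a slit. A conformal map then turns the optimal gain margin into a Nevanlinna--Pick problem \cite{T80,KT85,DFT92}. Yi, Chai and Zhang \cite{YCZ21} used this fact to find the best worst-case rate of average consensus with node memory. They rescaled the complex variable so that the rate became the radius of a disc, bounded that radius for all memory lengths by the optimal gain margin, and exhibited a protocol attaining the bound. Our argument has a similar outline. The parameter $\delta$ becomes a radius, and the controller must now handle the three gains $0$, $1$ and $\infty$. The omitted set is no longer connected, so the conformal map has to be replaced by a new extremal function.

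We construct this function from the positive eigenfunction of an explicit integral operator. Rescaling and truncating it gives a controller for every $\delta<\tanh L^*$, where $L^*$ is the half-length of the interval on which the operator has spectral radius one. We then compare an arbitrary closed loop with the extremal function by the argument principle, and conclude that no controller exists for $\delta\geq\tanh L^*$. Positivity of the operator also gives two-sided numerical bounds, which improve both of the bounds above.

Several ingredients are taken from earlier work. The reduction to zeros and $1$-points is that of \cite{B94,BRS95,BE13}. Lifting by the modular function and estimating the monodromy on an annulus is the method of \cite{BE13} and of the work on Gol'dberg's problem cited there. Counting the zeros of the difference between a competitor and an extremal function is a classical argument in Nevanlinna--Pick theory. To our knowledge, the extremal function, its integral equation and the resulting value of $\delta^*$ are new.

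Section II collects the tools and formulates the problem. Section III states the formula for $\delta^*$ and constructs the extremal function and the controllers. Section IV proves that no controller does better. Section V evaluates $\delta^*$, and Section VI concludes. The longer proofs are in the Appendix.

\section{Preliminaries and Problem Formulation}

This section recalls the classical results that we use, and then restates the problem in the unit disc.

\subsection{Modular function and positive integral operators}

We write $j=\sqrt{-1}$, $\mathbb{D}$ for the open unit disc and $\mathbb{H}$ for the upper half-plane. A holomorphic function $f$ is called real if $f(\bar z)=\overline{f(z)}$. A $1$-point of $f$ is a zero of $1-f$. Hyperbolic metrics have curvature $-1$. The following facts can be found in \cite{A79,A73}.

\begin{lemma}\label{lem:mod}
Let $\lambda$ be the elliptic modular function.

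(i) $\lambda:\mathbb{H}\to\mathbb{C}\setminus\{0,1\}$ is a covering map. Its deck group $\Gamma(2)$ consists of the M\"obius maps given by integer matrices of determinant $1$ that are congruent to the identity modulo $2$.

(ii) $\lambda(-1/\sigma)=1-\lambda(\sigma)$, and $\lambda(\sigma)=\Lambda(e^{j\pi\sigma})$, where $\Lambda(q)=16q+\cdots$ is real and holomorphic in $\mathbb{D}$. In particular, $\Lambda$ omits $1$ and vanishes only at $q=0$.

(iii) $\lambda$ maps the geodesic $\ell_0=\{\Re\sigma=0\}$ bijectively onto $(0,1)$, and the geodesic $\ell_1=\{\Re\sigma=1\}$ bijectively onto $(-\infty,0)$.

(iv) (Schwarz--Pick) If $f$ is holomorphic in $1<|\xi|<R_0$ and omits $0$ and $1$, then lifts of $f$ through $\lambda$ do not increase hyperbolic length. In this annulus the circle $|\xi|=\sqrt{R_0}$ has constant hyperbolic density and length $2\pi^2/\ln R_0$.

(v) (Schottky) If $f$ is holomorphic in $\mathbb{D}$ and omits $0$ and $1$, then $\ln|f(w)|\leq(7+\ln^+|f(0)|)\frac{1+|w|}{1-|w|}$.
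\end{lemma}

\begin{lemma}\label{lem:perron}
Let $K$ be an integral operator on the continuous functions on a compact interval, with a continuous and strictly positive kernel. Let $\rho$ be its spectral radius.

(i) $\rho>0$ is an eigenvalue with a strictly positive eigenfunction.

(ii) Let $\phi>0$ be continuous and $r>0$. If $K\phi>r\phi$ everywhere, then $\rho>r$. If $K\phi<r\phi$ everywhere, then $\rho<r$.
\end{lemma}

Part (i) is Jentzsch's theorem \cite{J12}. Part (ii) is the Collatz--Wielandt bound, and it follows by iterating the inequality.

\subsection{The Belgian chocolate problem}

A nonzero real polynomial is stable if all its roots have negative real parts. The plant (\ref{plant}) and a controller $C=N/D$ give the closed-loop polynomial
\begin{equation}
H(s)=(s^2-2\delta s+1)D(s)+(s^2-1)N(s). \label{H}
\end{equation}

\begin{definition}
A number $\delta\in(0,1)$ is admissible if (\ref{H}) holds for some stable polynomials $N,D,H$ with $\deg N=\deg D=\deg H-2$.
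\end{definition}

Let $T=PC/(1+PC)=(s^2-1)N/H$. When the loop gain is multiplied by $\kappa$, new closed-loop poles appear where $T=1/(1-\kappa)$. For an interval of gains, $T$ must therefore avoid a slit. Here the relevant gains are $\kappa=0,1,\infty$. Accordingly, in the right half-plane $T$ may take the values $1,\infty,0$ only where the plant forces it to. We pass to the disc by setting
\begin{equation}
w=\frac{1-s}{1+s},\qquad \delta=\tanh L,\qquad a=e^{-L}. \label{change}
\end{equation}
The unstable zero $s=1$ goes to $w=0$. Since $\delta=(1-a^2)/(1+a^2)$, the unstable poles go to $w=\pm ja$.

\begin{definition}
For $0<a<1$, let $\F(a)$ be the set of real holomorphic functions in $\mathbb{D}$ whose only zero is a simple zero at $0$, and whose only $1$-points are simple $1$-points at $\pm ja$. Let $\Fc(a)$ be the set of those $f\in\F(a)$ that are holomorphic near the closed disc and omit $0$ and $1$ on the unit circle.
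\end{definition}

\begin{lemma}\label{lem:reduce}
(i) $\delta$ is admissible if and only if $\Fc(a)$ is nonempty.

(ii) If $f\in\F(a)$ and $a<a'<1$, then $f(aw/a')$ belongs to $\Fc(a')$.
\end{lemma}

The proof is in the Appendix. By Lemma \ref{lem:reduce}, our task is to find the infimum of the numbers $a$ for which $\F(a)$ is nonempty.

\section{The Exact Threshold and the Extremal Function}

Define
\begin{equation}
b(x)=\frac{x\,e^{-x/2}}{\pi^2\sinh x},\qquad c(x)=\frac{1}{2\pi\cosh(x/2)},\qquad k(x,t)=b(x-t)+c(x+t), \label{kernel}
\end{equation}
with $b(0)=1/\pi^2$. The kernel $k$ is continuous and strictly positive. Let $\rho(L)$ be the spectral radius of
\begin{equation*}
(K_L\phi)(x)=\int_{-L}^{L}k(x,t)\phi(t)\,dt,\qquad |x|\leq L.
\end{equation*}

\begin{lemma}\label{lem:Lstar}
The function $\rho(L)$ is continuous and strictly increasing. There is a unique $L^*$ with $\rho(L^*)=1$, and $2.523<L^*<2.525$.
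\end{lemma}

The proof is in the Appendix. We put $a^*=e^{-L^*}$ and note that $a^*<0.1$. Our main result is the following.

\begin{theorem}\label{thm:main}
A number $\delta\in(0,1)$ is admissible if and only if
\begin{equation}
\delta<\delta^*:=\tanh L^*.
\end{equation}
\end{theorem}

Sufficiency is proved in this section, and necessity in Section IV.

\begin{remark}
Some authors require only $\deg N\leq\deg D$. This does not change the threshold. Even with no condition on the degrees, stable $N,D,H$ give a function $T$ in $\F(a)$. If $a<a^*$, Lemma \ref{lem:reduce}(ii) then gives an element of $\Fc(a^*)$, which Theorem \ref{thm:no} below excludes.
\end{remark}

\subsection{Explicit formula of the extremal function}

Let $L=L^*$, and let $\psi>0$ satisfy $K_L\psi=\psi$. Define
\begin{equation}
g(t)=\frac{\psi(t)+\psi(-t)}{2}+j\,\frac{\psi(t)-\psi(-t)}{2},\qquad m(z)=\frac{z}{2\pi^2\sinh(z/2)}. \label{g}
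\end{equation}
We work with the variable $z=\log w$. Let $\I$ be the union of the two segments $\{t\pm j\pi/2:|t|\leq L\}$, both oriented from left to right. Their left ends correspond to $w=\pm ja^*$. Define
\begin{align}
V(z)&=\int_{-L}^{L}\Big[m\big(z-t-\tfrac{j\pi}{2}\big)g(t)+m\big(z-t+\tfrac{j\pi}{2}\big)\overline{g(t)}\Big]dt, \label{V}\\
U(z)&=\frac{1}{2\pi}\int_{\I}\frac{V(\zeta)\,d\zeta}{\sinh((\zeta-z)/2)},\qquad \Theta(z)=\frac{U(z)}{V(z)}. \label{U}
\end{align}
The key properties of $\Theta$ are as follows. They are proved in the Appendix.

\begin{lemma}\label{lem:Theta}
The function $\Theta$ is real and odd, and it is holomorphic near every point of $\{|\Im z|\leq\pi\}\setminus\I$. Moreover:

(i) Near each segment of $\I$, with left end $\zeta_l$ and right end $\zeta_r$, the function $\Theta(z)-\frac1\pi\log\frac{z-\zeta_r}{z-\zeta_l}$ is holomorphic.

(ii) For $\Re z$ sufficiently negative, $1/\Theta(z)=-z/\pi+h(e^z)$, where $h$ is real and holomorphic near $0$.

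(iii) For real $x$, $1/\Theta(x+j\pi)=R(x)-j$, where $R$ is real-valued, $R(0)=0$, and $R(x)>0$ for $x<0$.

(iv) In $\{|\Im z|\leq\pi\}\setminus\I$, we have $\Re\Theta>0$ for $\Re z<0$, and $\Re\Theta=0$ for $\Re z=0$.
\end{lemma}

\begin{theorem}\label{thm:F}
The formula
\begin{equation}
F(e^z)=1-\Lambda\big(e^{-\pi\Theta(z)}\big),\qquad \Re z<0,\quad|\Im z|\leq\pi, \label{F}
\end{equation}
defines a function $F\in\F(a^*)$.
\end{theorem}

\begin{IEEEproof}
Let $Q=e^{-\pi\Theta}$. By Lemma \ref{lem:Theta}(i), $Q$ is holomorphic in the half-strip in (\ref{F}), and its only zeros there are simple zeros at $-L\pm j\pi/2$. By Lemma \ref{lem:Theta}(iv) and the maximum principle, $|Q|<1$ there. Hence the right side of (\ref{F}) is real and holomorphic, never vanishes, and has simple $1$-points at $-L\pm j\pi/2$ and no others.

Off $\I$, Lemma \ref{lem:mod}(ii) gives
\begin{equation}
1-\Lambda(Q)=1-\lambda(j\Theta)=\lambda(j/\Theta). \label{Flift}
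\end{equation}
On $\Im z=\pi$ we have $j/\Theta=1+jR\in\ell_1$, so (\ref{Flift}) is real there. By symmetry it takes the same values on $\Im z=-\pi$. Thus $F$ is continuous across $(-1,0)$, and it is holomorphic in $\mathbb{D}\setminus\{0\}$ by Morera's theorem. Near $w=0$, Lemma \ref{lem:Theta}(ii) and (\ref{Flift}) give $F(w)=\Lambda(we^{-\pi h(w)})$. So $F$ has a simple zero at $0$.
\end{IEEEproof}

\subsection{Controllers below the threshold}

If $\delta<\delta^*$, then $a>a^*$. By Theorem \ref{thm:F} and Lemma \ref{lem:reduce}, $\delta$ is admissible. This proves sufficiency in Theorem \ref{thm:main}. The controller is obtained from a Taylor polynomial of $F(a^*w/a)$, and its order can be bounded.

\begin{corollary}\label{cor:order}
As $\delta\uparrow\delta^*$, the plant (\ref{plant}) is stabilized by a stable and minimum phase controller of order $O((\delta^*-\delta)^{-2})$.
\end{corollary}

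The proof is in the Appendix.

\section{Optimality over Controllers of All Orders}

In this section we show that $F$ cannot be improved. As with the optimal gain margin, the argument concerns all holomorphic closed-loop functions, so the order of the controller plays no role.

\begin{theorem}\label{thm:no}
The set $\Fc(a^*)$ is empty.
\end{theorem}

The proof compares $\Theta$ with the corresponding function of a competitor. Let
\begin{equation*}
\Pi=\{z:\Re z\leq0,\ 0\leq\Im z\leq\pi\},\qquad \zeta_0=-L^*+j\pi/2,
\end{equation*}
and let $J$ be the segment from $\zeta_0$ to $j\pi/2$. The next lemma, proved in the Appendix, says that every competitor has the same branching as $F$.

\begin{lemma}\label{lem:lift}
Let $f\in\Fc(a^*)$ with $f'(0)>0$. There is a function $\Theta_f$, holomorphic near every point of $\Pi\setminus J$, with the following properties.

(i) $\Re\Theta_f>0$, also for the one-sided limits on $J\setminus\{\zeta_0\}$. With the logarithm cut along $J$, the function $\Theta_f(z)+\frac1\pi\log(z-\zeta_0)$ extends holomorphically across $J$.

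(ii) For $\Re z$ sufficiently negative, $1/\Theta_f(z)=-z/\pi+h_f(e^z)$, where $h_f$ is real and holomorphic near $0$.

(iii) For $x\leq0$, $\Theta_f(x)$ is real and $1/\Theta_f(x+j\pi)=R_f(x)-j$ with $R_f(x)>0$.
\end{lemma}

\begin{IEEEproof}[Proof of Theorem \ref{thm:no}]
Suppose that $f\in\Fc(a^*)$. Replacing $f(w)$ by $f(-w)$ if necessary, we may assume $f'(0)>0$. Put
\begin{equation*}
E=\Theta_f-\Theta,\qquad G=\frac1{\Theta_f}-\frac1\Theta,\qquad\text{so that}\quad E=-\Theta_f\,\Theta\,G.
\end{equation*}
By part (i) of Lemmas \ref{lem:Theta} and \ref{lem:lift}, the logarithmic singularities cancel, and $E$ is holomorphic on all of $\Pi$. On the right side $\Re z=0$ of $\Pi$ we have $\Re E=\Re\Theta_f>0$. In particular $E\not\equiv0$.

By part (iii) of the two lemmas and the reality of $\Theta$, the function $G$ is real on both horizontal sides of $\Pi$, apart from the point $z=0$ where $\Theta$ vanishes. By part (ii), for $\Re z$ sufficiently negative,
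\begin{equation}
G=h_f(w)-h(w)=G_0w^n(1+O(w)),\qquad w=e^z, \label{Gleft}
\end{equation}
with a real $G_0\neq0$ and an integer $n\geq0$.

Take $M$ large, and follow the boundary of $\Pi\cap\{\Re z\geq-M\}$ counterclockwise from $z=0$. Avoid the finitely many zeros of $E$ on the horizontal sides by small semicircles inside $\Pi$. We compute the total change of $\arg E$.

\emph{The right side.} Let $\theta\in(0,\pi/2)$ be the argument of $\Theta_f(j\pi)=1/(R_f(0)-j)$. We have $E(0)=\Theta_f(0)>0$. Since $\Theta(j\pi)=j$ and $G(j\pi)=R_f(0)$, we also have $E(j\pi)=-jR_f(0)\Theta_f(j\pi)$. As $\Re E>0$ on this side, $\arg E$ changes by $\theta-\pi/2$.

\emph{The other three sides, factor $\Theta_f\Theta$.} This part of the contour does not meet $J$. Between its endpoints, both $\Theta_f$ and $\Theta$ lie in the open right half-plane. Their arguments start at $\theta$ and $\pi/2$, and they end at $0$ because both functions are positive on the negative real axis. So $\arg(\Theta_f\Theta)$ changes by $-\theta-\pi/2$.

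\emph{The other three sides, factor $G$.} The argument of $G$ is constant on the straight horizontal pieces. It changes by $-n'\pi$ on a semicircle around a zero of order $n'$. By (\ref{Gleft}), it changes by $-n\pi$ on the left side, which is traversed downwards. So $\arg G$ changes by an amount that is at most $0$.

The total change of $\arg E$ is therefore at most $-\pi$. By the argument principle it equals $2\pi$ times the number of zeros of $E$ inside the contour, which is nonnegative. This is a contradiction.
\end{IEEEproof}

We can now finish the proof of Theorem \ref{thm:main}. If some $\delta\geq\delta^*$ were admissible, then $\Fc(a)$ would be nonempty for some $a\leq a^*$. By Lemma \ref{lem:reduce}(ii), $\Fc(a^*)$ would be nonempty, contrary to Theorem \ref{thm:no}.

\begin{remark}
In the gain margin problem, the bound comes from the Schwarz--Pick lemma alone. Here that lemma is used only in Lemma \ref{lem:lift}, to fix the branching of a competitor. The sharp constant comes from the comparison with $\Theta$.
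\end{remark}

\section{Numerical Evaluation}

This section locates $L^*$ by applying Lemma \ref{lem:perron}(ii) to one explicit test function. It uses nothing from Sections III and IV except the definition of $K_L$.

\begin{theorem}\label{thm:num}
We have $\rho(2.523)<1<\rho(2.525)$. Consequently
\begin{equation*}
0.98721<\delta^*<0.98727.
\end{equation*}
\end{theorem}

Let $L_0=2.524$, and let $t_i$ and $\omega_i$, $i=1,\dots,8$, be the nodes and weights of the eight-point Gauss--Legendre rule on $[-L_0,L_0]$. With the numbers $p_i$ in Table \ref{tab:test}, define
\begin{equation}
\phi(x)=\sum_{i=1}^8\omega_i\,p_i\,k(x,t_i),\qquad S=\sum_{i=1}^8\omega_ip_i=4.6933\ldots \label{test}
\end{equation}
The last column of the table is obtained by evaluating the sum in (\ref{test}). It shows that
\begin{equation}
|\phi(t_i)-p_i|<10^{-5},\qquad i=1,\dots,8. \label{resid}
\end{equation}

\begin{table}[htbp]
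\centering
\caption{The test function. The $p_i$ are exact, and the other entries are rounded.}
\label{tab:test}
\begin{tabular}{r|ccc}
\hline
$t_i$ & $\omega_i$ & $p_i$ & $\phi(t_i)$\\
\hline
$-2.4237716$ & $0.2555008$ & $1.008580$ & $1.008585$\\
$-2.0107862$ & $0.5612897$ & $1.051252$ & $1.051257$\\
$-1.3264438$ & $0.7917956$ & $1.085260$ & $1.085265$\\
$-0.4629890$ & $0.9154139$ & $1.059299$ & $1.059305$\\
$0.4629890$ & $0.9154139$ & $0.953339$ & $0.953344$\\
$1.3264438$ & $0.7917956$ & $0.798372$ & $0.798378$\\
$2.0107862$ & $0.5612897$ & $0.654190$ & $0.654196$\\
$2.4237716$ & $0.2555008$ & $0.565798$ & $0.565803$\\
\hline
\end{tabular}
\end{table}

The Appendix deduces Theorem \ref{thm:num} from (\ref{resid}). Table \ref{tab:comp} compares the result with earlier bounds. For example, $\delta=0.987$ is admissible and $\delta=0.988$ is not.

\begin{table}[htbp]
\centering
\caption{Bounds on the threshold $\delta^*$}
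\label{tab:comp}
\begin{tabular}{l|cc}
\hline
Source & Lower bound & Upper bound\\
\hline
Burke et al.\ \cite{BHLO06} & $0.94375$ & \\
Chang and Sahinidis \cite{CS07} & $0.973974$ & \\
Charles and Boston \cite{CB18} & $0.9808348$ & \\
Bergweiler and Eremenko \cite{BE13} & & $0.999579$\\
Theorem \ref{thm:num} & $0.98721$ & $0.98727$\\
\hline
\end{tabular}
\end{table}

\begin{remark}
The quadrature bound (\ref{quad}) decreases geometrically with the number of nodes, so more digits can be certified in the same way. The discretized problem suggests $L^*\approx2.52398$ and $\delta^*\approx0.987237$. We do not claim to have proved the digits beyond those in Theorem \ref{thm:num}.
\end{remark}

\section{Conclusion}

We have determined the threshold of the Belgian chocolate problem. A stable and minimum phase stabilizing controller exists exactly when $\delta<\tanh L^*$, where $L^*$ is the half-length at which the positive kernel (\ref{kernel}) has spectral radius one. The threshold equals $0.9872\ldots$, and it is not attained. The proof follows the pattern of the gain margin solution: an extremal closed-loop function is constructed, rescaled to give controllers, and compared with all competitors.

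We have not determined how fast the least controller order must grow as $\delta\uparrow\delta^*$. Corollary \ref{cor:order} gives only an upper bound.

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:reduce}}

Part (ii) is immediate. For (i), let $\delta$ be admissible. Then $T=(s^2-1)N/H$ and $1-T=(s^2-2\delta s+1)D/H$ are finite and nonzero at $s=\infty$. Since $N,D,H$ are stable, $T$ belongs to $\Fc(a)$ as a function of $w$.

Conversely, let $f\in\Fc(a)$, and let $f_n$ be its Taylor polynomial of degree $n\geq2$. Put
\begin{equation}
p(w)=f_n(w)+\alpha_nw+\beta_nw^2, \label{poly}
\end{equation}
where the real numbers $\alpha_n,\beta_n$ are chosen so that $p(ja)=1$. Then $p(0)=0$, $p(\pm ja)=1$, and $p\to f$ uniformly on the closed disc as $n\to\infty$. Once
\begin{equation}
|p-f|<\min\{|f|,|1-f|\}\quad\text{on }|w|=1, \label{rouche}
\end{equation}
Rouch\'e's theorem gives $p\in\Fc(a)$. Let $n_0=\deg p$, substitute $w=(1-s)/(1+s)$, and set
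\begin{equation*}
H=(1+s)^{n_0+1},\qquad N=\frac{Hp}{s^2-1},\qquad D=\frac{H(1-p)}{s^2-2\delta s+1}.
\end{equation*}
These are real polynomials satisfying (\ref{H}). They are stable because $p$ has no other zeros or $1$-points in the closed disc. Since $p(-1)\notin\{0,1\}$,  both $N$ and $D$ have degree $n_0-1$.

\subsection{Proof of Lemma \ref{lem:Lstar}}

Let $L<L'$, and let $\psi'$ be the positive eigenfunction of $K_{L'}$. On $[-L,L]$ we have $K_L\psi'<\rho(L')\psi'$, so $\rho(L)<\rho(L')$.

After rescaling, $K_L$ has the kernel $Lk(Lx,Lt)$ on $[-1,1]^2$. The ratio of the kernels for $L'$ and $L$ tends to $1$ uniformly as $L'\to L$. By Lemma \ref{lem:perron}, $\rho(L')/\rho(L)\to1$. The remaining statements follow from the inequalities $\rho(2.523)<1<\rho(2.525)$, which are proved in Part F.

\subsection{Proof of Lemma \ref{lem:Theta}}

\emph{1) The function $V$.} Let $d(x)=xc(x)/\pi$. For real $x$, direct calculation gives
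\begin{equation}
m(x\pm j\pi)=c(x)\mp jd(x),\qquad m(x)\mp d(x)=b(\pm x). \label{ident}
\end{equation}
Write $g=u+jv$, so that $u(t)\pm v(t)=\psi(\pm t)$. Since $\psi>0$,
\begin{equation}
|\arg g(t)|<\pi/4,\qquad g(-t)=\overline{g(t)}. \label{cone}
\end{equation}
The function $m$ is real, even and holomorphic in $|\Im z|<2\pi$. Hence $V$ is real, even and holomorphic in $|\Im z|<3\pi/2$. It tends to $0$ as $|\Re z|\to\infty$, uniformly in $|\Im z|\leq\pi$.

Let $*$ denote convolution over $[-L,L]$. By (\ref{V}) and (\ref{ident}),
\begin{equation*}
V(\cdot+j\pi/2)=m*(u+jv)+(c-jd)*(u-jv).
\end{equation*}
The sum of the real and imaginary parts of this expression is $(m-d)*(u+v)+c*(u-v)$. At the point $x$ it equals $(K_L\psi)(x)=\psi(x)$. Their difference is $(m+d)*(u-v)+c*(u+v)$, which equals $(K_L\psi)(-x)=\psi(-x)$. Thus $V(x+j\pi/2)=g(x)$ for $|x|\leq L$, and
\begin{equation}
V(z)=\int_{\I}m(z-\zeta)V(\zeta)\,d\zeta. \label{Veq}
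\end{equation}

\emph{2) $V$ has no zeros.} The function $U$ is real and odd. It is holomorphic off $\I+2\pi j\mathbb{Z}$, and $U(z+2\pi j)=-U(z)$. For real $x$, put
\begin{equation*}
\eta(x)=\frac1{2\pi}\int_{\I}\frac{V(\zeta)\,d\zeta}{\cosh((\zeta-x)/2)}
=\frac1\pi\Re\int_{-L}^{L}\frac{g(t)\,dt}{\cosh((t-x)/2+j\pi/4)}.
\end{equation*}
The last denominator has its argument in $(-\pi/4,\pi/4)$, so $\eta>0$ by (\ref{cone}). From (\ref{U}), (\ref{Veq}) and the identity $m(z+j\pi)+m(z-j\pi)=1/(\pi\cosh(z/2))$, we get
\begin{equation}
U(x+j\pi)=j\eta(x),\qquad \Re V(x\pm j\pi)=\eta(x). \label{bdry}
\end{equation}
By the minimum principle, $\Re V>0$ in $|\Im z|\leq\pi$. This proves the first statement of the lemma.

\emph{3) Proof of (i).} For $\zeta$ and $z$ near one segment of $\I$, the function
\begin{equation*}
\frac{V(\zeta)}{2\pi\sinh((\zeta-z)/2)}-\frac{V(z)}{\pi(\zeta-z)}
\end{equation*}
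is holomorphic in both variables. Integrating over that segment gives
\begin{equation}
U(z)=\frac{V(z)}{\pi}\log\frac{z-\zeta_r}{z-\zeta_l}+(\text{a holomorphic function}), \label{Ulog}
\end{equation}
and (i) follows.

\emph{4) Proof of (ii).} By (\ref{Veq}),
\begin{equation}
V(z)=-\frac z\pi U(z)+\widetilde V(z),\qquad \widetilde V(z)=\frac1{2\pi^2}\int_{\I}\frac{\zeta V(\zeta)\,d\zeta}{\sinh((\zeta-z)/2)}. \label{split}
\end{equation}
With $w=e^z$ we have $1/\sinh((\zeta-z)/2)=2e^{z/2}e^{-\zeta/2}/(1-we^{-\zeta})$. Hence, for $\Re z<-L$,
\begin{equation*}
U=e^{z/2}U_0(w),\qquad \widetilde V=e^{z/2}V_0(w),
\end{equation*}
where $U_0$ and $V_0$ are real and holomorphic in $|w|<a^*$. Also
\begin{equation*}
U_0(0)=\frac1\pi\int_{\I}V(\zeta)e^{-\zeta/2}d\zeta=\frac{\sqrt2}{\pi}\int_{-L}^{L}\psi(t)e^{-t/2}dt>0.
\end{equation*}
So (ii) holds with $h=V_0/U_0$.

\emph{5) Proof of (iii).} By (\ref{bdry}), $1/\Theta(x+j\pi)=R(x)-j$ with $R(x)=\Im V(x+j\pi)/\eta(x)$. Since $V$ is real and even, it takes real values on the imaginary axis, and so $R(0)=0$. It remains to show that $R'<0$.

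Consider the Wronskian $W=U'V-UV'$, which is real and even. By (\ref{split}),
\begin{equation*}
W=U'\widetilde V-U\widetilde V'+U^2/\pi .
\end{equation*}
This expression has period $2\pi j$, so it is a function of $w$. It equals $U_0(0)^2w/\pi+O(w^2)$ as $w\to0$. By (\ref{Ulog}), $W$ extends across $\I$, with simple poles at the four endpoints and residue $-V(\zeta_l)^2/\pi$ at a left end $\zeta_l$.

Thus $W$ is a rational function of $w$ that is invariant under $w\mapsto1/w$ and vanishes at $0$ and $\infty$. Its only poles are simple poles at $\pm ja^*$ and $\pm j/a^*$. Therefore
\begin{equation*}
W(z)=\frac{\alpha\cosh z+\beta}{\cosh^2z+\sinh^2L}
\end{equation*}
with real $\alpha$ and $\beta$. The behaviour at $w=0$ gives $\alpha=U_0(0)^2/(2\pi)>0$. The residue at $-L+j\pi/2$ gives
\begin{equation*}
\frac{\beta-j\alpha\sinh L}{\sinh2L}=-\frac{g(-L)^2}{\pi}.
\end{equation*}
Since $\Re\,g(-L)^2=\psi(L)\psi(-L)>0$, we have $\beta<0$. Now $\cosh(x+j\pi)=-\cosh x$, so $W(x+j\pi)<0$ for all real $x$. Finally, $(1/\Theta)'=-W/U^2$ and (\ref{bdry}) give $R'(x)=W(x+j\pi)/\eta(x)^2<0$.

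\emph{6) Proof of (iv).} On the imaginary axis, $U$ is purely imaginary and $V$ is real, so $\Re\Theta=0$. By (i), $Q=e^{-\pi\Theta}$ is holomorphic on $\{\Re z\leq0,\ |\Im z|\leq\pi\}$. It satisfies $|Q|=1$ on the right side. By (iii) and symmetry, $|Q|<1$ on the horizontal sides for $\Re z<0$. By (ii), $Q\to1$ uniformly as $\Re z\to-\infty$. The maximum principle gives $|Q|<1$ for $\Re z<0$, which is (iv).

\subsection{Proof of Corollary \ref{cor:order}}

The functions $F$, $1/F$ and $1/(1-F)$ omit $0$ and $1$ in every disc of radius $1/4$ centred on the circle $|w|=3/4$. By Lemma \ref{lem:mod}(v), their moduli on $|w|=r\in[3/4,1)$ are at most $e^{C_1/(1-r)}$, for a constant $C_1$.

Let $\delta=\tanh(L^*-\varepsilon)$ with $\varepsilon>0$ small, and let $f(w)=F(e^{-\varepsilon}w)$. The right side of (\ref{rouche}) is at least $e^{-C_2/\varepsilon}$. Cauchy's estimate for $F$ on $|w|=e^{-\varepsilon/2}$ shows that the polynomial (\ref{poly}) satisfies $|p-f|\leq e^{C_3/\varepsilon-n\varepsilon/2}$ on the closed disc. Here $C_2$ and $C_3$ do not depend on $\varepsilon$ or $n$. So (\ref{rouche}) holds for some $n=O(\varepsilon^{-2})$. The controller in Part A has order at most $n-1$, and $\varepsilon\geq\delta^*-\delta$.

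\subsection{Proof of Lemma \ref{lem:lift}}

\emph{1) The lift.} Since $f$ is real, has no real $1$-point and satisfies $f'(0)>0$, we have $0<f<1$ on $(0,1]$ and $f<0$ on $[-1,0)$. The set $\Pi\setminus J$ is simply connected, and $f(e^z)$ omits $0$ and $1$ on it. So there is a unique holomorphic $\sigma_f$, with values in $\mathbb{H}$, such that
\begin{equation*}
f(e^z)=\lambda(\sigma_f(z)),\qquad \sigma_f(x)\in\ell_0\ \text{ for }x\leq0.
\end{equation*}
It has one-sided limits in $\mathbb{H}$ on $J\setminus\{\zeta_0\}$. Put $\Theta_f=j/\sigma_f$. Then $\Re\Theta_f>0$, and $\Theta_f$ is real on the real axis.

Let $\Lambda^{-1}$ be the local inverse of $\Lambda$ at $0$, and put $h_f(w)=-\frac1\pi\log(\Lambda^{-1}(f(w))/w)$, with $h_f(0)$ real. For $\Re z$ sufficiently negative, $j(-z/\pi+h_f(e^z))$ is a lift of $f(e^z)$ that lies on $\ell_0$ for real $z$. So it equals $\sigma_f$, which proves (ii).

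In particular, $\sigma_f(x+j\pi)\in\ell_1$ for very negative $x$. By Lemma \ref{lem:mod}(i) and (iii), $\ell_1$ is a connected component of $\lambda^{-1}((-\infty,0))$. Hence $\sigma_f(x+j\pi)\in\ell_1$ for all $x\leq0$, which proves (iii).

\emph{2) The branching at $\zeta_0$.} Near $\zeta_0$, the function $q_f(z)=\Lambda^{-1}(1-f(e^z))$ is holomorphic with a simple zero at $\zeta_0$. Define $\tilde\sigma$ near $\zeta_0$ and off $J$ by
\begin{equation*}
-1/\tilde\sigma=\frac1{j\pi}\log q_f .
\end{equation*}
By Lemma \ref{lem:mod}(ii), $\tilde\sigma$ is also a lift of $f(e^z)$. Hence $\sigma_f=\gamma\tilde\sigma$ for some $\gamma\in\Gamma(2)$. Let $(\mu,\nu)^T$ be the second column of $\gamma$. Then $\mu$ is even and $\nu$ is odd, and we may take $\nu>0$.

When $z$ goes counterclockwise around $\zeta_0$, from the upper side of $J$ to the lower side, $-1/\tilde\sigma$ increases by $2$. The lower and upper limits of $\sigma_f$ are therefore related by
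\begin{equation}
\sigma_f^-=B\sigma_f^+,\qquad
B=\gamma\begin{pmatrix}1&0\\-2&1\end{pmatrix}\gamma^{-1}
=\begin{pmatrix}1-2\mu\nu&2\mu^2\\-2\nu^2&1+2\mu\nu\end{pmatrix}. \label{B}
\end{equation}
By analytic continuation, this holds on all of $J\setminus\{\zeta_0\}$.

Suppose that $\mu=0$. Then $-1/\sigma_f$ and $-1/\tilde\sigma$ differ by an even integer. So $\Theta_f=-\frac1\pi\log q_f$ near $\zeta_0$ for a suitable branch, and $\Theta_f^+-\Theta_f^-=2j$ along $J$. This gives (i). It remains to show that $\mu=0$.

\emph{3) An upper bound on a distance.} Write $a=a^*$ and $R_0=(1+\sqrt{1-a^2})/a$. The map $w=\frac{ja}2(\xi+1/\xi)$ takes the annulus $1<|\xi|<R_0$ conformally into $\mathbb{D}\setminus[-ja,ja]$, where $f$ omits $0$ and $1$. The circle $|\xi|=\sqrt{R_0}$ goes to an ellipse. The upper half of this ellipse runs from the positive to the negative real axis, and it crosses the imaginary axis once, above $ja$.

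By (\ref{B}), the continuation of $\sigma_f$ along this half-ellipse is a path from $\ell_0$ to $B\ell_1$. Since $a<0.1$, we have $\ln R_0>2.99$. By Lemma \ref{lem:mod}(iv), the hyperbolic distance $\Delta$ between $\ell_0$ and $B\ell_1$ satisfies
\begin{equation}
\Delta\leq\pi^2/\ln R_0<3.31,\qquad\text{so}\quad\cosh\Delta<14. \label{dist}
\end{equation}

\emph{4) The exact distance.} The endpoints of $B\ell_1$ are
\begin{equation*}
x_1=B(\infty)=\frac{1-2\mu\nu}{-2\nu^2},\qquad x_2=B(1)=\frac{1-2\mu(\nu-\mu)}{1-2\nu(\nu-\mu)}.
\end{equation*}
Since $\det B=1$, we get $x_1/x_2=(n+1)/n$ with $n=2\nu^2(2\mu(\nu-\mu)-1)$. The integer $n$ is even and nonzero, so $x_1$ and $x_2$ have the same sign. The distance from $\ell_0$ to the geodesic with these endpoints satisfies
\begin{equation*}
\cosh\Delta=\frac{|x_1+x_2|}{|x_1-x_2|}=|2n+1|.
\end{equation*}
Suppose that $\mu\neq0$. Then $\mu(\nu-\mu)$ is even and nonzero. If $\nu\geq3$, this gives $|n|\geq54$. If $\nu=1$, then $\mu(1-\mu)\leq-2$, and so $n\leq-10$. In both cases $\cosh\Delta\geq19$, which contradicts (\ref{dist}). Hence $\mu=0$.

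\subsection{Proof of Theorem \ref{thm:num}}

\emph{1) Quadrature error.} With the convention $\hat c(\xi)=\int c(x)e^{-j\xi x}dx$, the Fourier transforms of $c$, $m$ and $d(x)=xc(x)/\pi$ are
\begin{equation*}
\hat c=\operatorname{sech}\pi\xi,\qquad \hat m=\operatorname{sech}^2\pi\xi,\qquad \hat d=-j\operatorname{sech}\pi\xi\,\tanh\pi\xi .
\end{equation*}
Since $b=m-d$, we get $|\hat b|=\operatorname{sech}\pi\xi$. Hence, for real $x$ and $y$, each of the functions $t\mapsto k(x,t)$ and $t\mapsto k(t,y)$ is a superposition of exponentials $e^{j\xi t}$ with a density of modulus at most $\frac1\pi\operatorname{sech}\pi\xi$. In particular $k\leq1/\pi$.

The density of the product $k(x,t)k(t,y)$ is bounded by the convolution of these bounds, which is $2\xi/(\pi^2\sinh\pi\xi)$. So the $2n$-th derivative of the product in $t$ has modulus at most
\begin{equation*}
\frac4{\pi^2}\int_0^\infty\frac{\xi^{2n+1}}{\sinh\pi\xi}\,d\xi=\frac{8(2n+1)!}{\pi^{2n+4}}\,Z_n,\qquad Z_n=\sum_{l\geq0}(2l+1)^{-2n-2}.
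\end{equation*}
The error of the $n$-point Gauss rule on an interval of length $2L_0$ is at most $\frac{(2L_0)^{2n+1}(n!)^4}{(2n+1)((2n)!)^3}$ times the maximum modulus of the $2n$-th derivative \cite{DR84}. For the product, the error is therefore at most
\begin{equation}
\frac{8Z_n}{\pi^3}\Big(\frac{2L_0}{\pi}\Big)^{2n+1}\binom{2n}{n}^{-2}. \label{quad}
\end{equation}
For $n=8$ and $L_0=2.524$, this is less than $5\times10^{-6}$.

Apply the rule to $k(x,t)\phi(t)$, term by term in (\ref{test}). The error is less than $5\times10^{-6}S$, and the quadrature sum is
\begin{equation*}
\sum_i\omega_ik(x,t_i)\phi(t_i)=\phi(x)+\sum_i\omega_ik(x,t_i)\big(\phi(t_i)-p_i\big).
\end{equation*}
By (\ref{resid}), the last sum has modulus at most $10^{-5}\cdot2L_0/\pi$, which is less than $3.5\times10^{-6}S$. Hence, for all real $x$,
\begin{equation}
\Big|\int_{-L_0}^{L_0}k(x,t)\phi(t)\,dt-\phi(x)\Big|<8.5\times10^{-6}S. \label{near}
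\end{equation}

\emph{2) A lower bound on the kernel.} Let $|x|,|t|\leq2.53$ and $y=|x-t|$. Then $|x+t|\leq5.06-y$. The functions $b$ and $c$ decrease on $[0,\infty)$, and $b(-y)\geq b(y)$. So $k(x,t)\geq b(y)+c(5.06-y)$. For $y$ in $[0,1]$, $[1,1.5]$, $[1.5,2]$, $[2,3]$ and $[3,5.06]$, this is at least
\begin{gather*}
b(1)+c(5.06)>0.077,\qquad b(1.5)+c(4.06)>0.074,\qquad b(2)+c(3.56)>0.072,\\
b(3)+c(3.06)>0.072,\qquad c(2.06)>0.1,
\end{gather*}
respectively. Thus $k(x,t)\geq0.07$, and $\phi(t)\geq0.07S$ by (\ref{test}).

\emph{3) Changing the interval.} Replacing $L_0$ by $L_0\pm0.001$ adds or removes two intervals of length $0.001$. By step 2, this increases or decreases the integral in (\ref{near}) by at least
\begin{equation*}
0.002\times0.07^2\,S=9.8\times10^{-6}S.
\end{equation*}
Therefore $K_{2.525}\phi>\phi$ and $K_{2.523}\phi<\phi$ on the respective intervals. Lemma \ref{lem:perron}(ii) gives $\rho(2.523)<1<\rho(2.525)$. Finally, $\tanh2.523>0.98721$ and $\tanh2.525<0.98727$.

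\end{document}
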